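# The p-Poisson problem can be solved in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $1<p<\infty$, the piecewise linear finite element discretization of the $p$-Poisson problem on a shape-regular mesh with $m$ elements can be solved to relative energy accuracy $\varepsilon$ in $m(\log m)^{O(1)}\log(1/\varepsilon)$ operations. The algorithm is randomized. It uses no regularization and assumes nothing about the regularity of the solution, the mesh grading or the coefficient contrast. The same bound holds for the $p$-Laplacian and for $p$-norm flows on arbitrary weighted undirected graphs, where the best previous bound was $m^{1+o(1)}$.

## 1. Introduction

Diening, Fornasier, Tomasi and Wank [1] set out to solve
$$-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=f$$
with guaranteed performance. For $1<p\le2$ they prove that a relaxed Kačanov iteration converges at an algebraic rate. Their experiments suggest that much more is possible: geometric convergence, and a total cost proportional to the number of unknowns. We prove that this performance is attainable, up to logarithmic factors, for all $p$ and all data.

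### 1.1 Results

We consider two energies.

**(FE)** Take a conforming shape-regular simplicial mesh, with $m$ elements, of a bounded polyhedral domain $\Omega\subset\mathbb R^d$. Let $\omega>0$ be constant on each element. For continuous piecewise affine $x:\Omega\to\mathbb R^n$ vanishing on $\partial\Omega$, put
$$J(x)=\frac1p\int_\Omega\omega|\nabla x|^p-\langle f,x\rangle .$$
The functional $f$ is given by its load vector.

**(G)** Take a connected graph with $m$ edges and weights $\omega_e>0$. Write $\nabla_ex=x_v-x_w$ for an edge $e=vw$. For $x$ vanishing at a fixed vertex, put
$$J(x)=\frac1p\sum_e\omega_e|\nabla_ex|^p-\langle f,x\rangle .$$

**Theorem 1.** *Let $1<p<\infty$, $m\ge2$ and $2^{-m}\le\varepsilon\le\frac12$. In both cases a randomized algorithm uses*
$$O\big(m(\log m)^{\beta}\log(1/\varepsilon)\big)$$
*operations and returns, with probability at least $1-m^{-10}$, an $x$ with*
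$$J(x)-\min J\le\varepsilon\,(J(0)-\min J).$$
*The exponent $\beta$ depends only on $p$. The implied constant depends only on $p$ and, in case (FE), on $d$, $n$ and the shape regularity.*

In particular, suppose a sequence of meshes, uniform or graded, has energy discretization error $O(m^{-s})$. Then that error is attained at cost $m(\log m)^{O(1)}$.

**Corollary 2.** *Fix $1<p'<\infty$. On any connected undirected graph with positive weights, a flow that meets prescribed demands exactly and minimizes the weighted $p'$-norm within a factor $1+\varepsilon$ can be computed with the same type of guarantee.*

We count operations in exact real arithmetic. Powers, logarithms, rounding and drawing a random number each cost one operation.

The exponent $\beta$ is large, and I do not claim that the algorithm is practical. It is a multilevel method, not the Kačanov iteration. The question in [1] about a relaxation-independent rate for that particular iteration is not decided here.

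### 1.2 Previous results

*Finite elements.* The Kačanov analysis of [1] was extended to $p>2$ in [2] and to graphs in [3]. The proved contraction factors tend to one as the relaxation is removed. The theory of cost-optimal adaptive methods [4] assumes a strongly monotone Lipschitz operator, which excludes the $p$-Laplacian. Loisel proved that about $\sqrt m$ Newton steps suffice [5]. He also obtained nearly linear cost on quasi-uniform meshes under regularity hypotheses on the central path, including a reverse Hölder inequality [6]. I know of no previous unconditional nearly linear bound in the generality of (FE).

*Graphs.* For $p=2$, nearly linear time is the theorem of Spielman and Teng [7]. For other $p$, the results of [8, 9] were superseded by the $m^{1+o(1)}$ algorithm of Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva for convex flows [10]. Its overhead exceeds every power of $\log m$, and it assumes bounds on the numerical range of the data. Nearly linear time is known for minimum-cost flow on planar graphs [11]. Theorem 1 gives polylogarithmic overhead on all graphs, with no dependence on the weights.

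### 1.3 Method

By the shifted N-function estimates of [1], or iterative refinement as in [8], it suffices to solve an Orlicz-type problem on a graph up to a constant factor. We do this recursively, following the pattern of [7, 12].

We select about $m/k$ coarse vertices. On functions that vanish at these vertices, the problem has condition number $(k\log m)^{O(1)}$. This follows from a discrete Lipschitz truncation (Section 5).

The main new step is a trace theorem (Section 4). It replaces the energy induced on the coarse vertices by a sparse graph energy. The loss is polylogarithmic in $m$ and **independent of $k$**. Taking $k$ to be a large power of $\log m$ then closes the recursion. The related flow emulators of [13] lose more than polylogarithmic factors.

Several ingredients adapt known ideas. Lemma 5 follows Goldberg and Tarjan [14]. Lemma 6 is a cut-matching game [15], run without stopping [16] and on all parts at once [17], with linked boundaries as in [18]. The separator tree is inspired by [16]. Discarding edges at random to control path lengths is inspired by [19]. The only substantial algorithm we import is that of Sleator and Tarjan [20]: a blocking flow in an acyclic network of size $m$ can be found in $O(m\log m)$ operations.

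## 2. Graph energies and oracles

Fix $1<\sigma\le2\le q<\infty$. Constants, including those in exponents $O(1)$, may depend on $\sigma$ and $q$.

Call an even $C^1$ function $\phi$ with $\phi(0)=0$ *admissible* if, on $(0,\infty)$, the derivative $\phi'$ is positive, $\phi'(t)/t^{\sigma-1}$ is nondecreasing, and $\phi'(t)/t^{q-1}$ is nonincreasing. Such a function is convex, satisfies $t\phi'(t)\le q\phi(t)$, and
$$s^\sigma\phi(t)\le\phi(st)\le s^q\phi(t)\qquad(s\ge1).\tag{1}$$

A *graph energy* is a function
$$\Theta(x)=\sum_e\phi_e(\nabla_ex)$$
on a connected multigraph with $m$ edges. Here $x$ vanishes at a ground vertex $o$, each $\phi_e$ is admissible, and $\phi_e,\phi_e',\phi_e^{-1}$ can be evaluated in $O(1)$ operations. Loops are always discarded.

Let $\|\cdot\|$ be the norm with unit ball $\{\Theta\le1\}$. Then $\|x\|\le\max\{1,\Theta(x)\}$. With $a_e=\phi_e^{-1}(1)>0$,
$$\max_e|\nabla_ex|/a_e\le\|x\|\le m\max_e|\nabla_ex|/a_e.\tag{2}$$

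For a subspace $Y$ put $\|b\|_Y=\max\{\langle b,y\rangle:y\in Y,\ \|y\|\le1\}$. We write $\|b\|_*$ when $Y$ is the whole space. An *$A$-oracle for $Y$* takes $b$ and returns $y\in Y$ with
$$\|y\|\le1,\qquad\langle b,y\rangle\ge\|b\|_Y/A .$$
An oracle for $\Theta$ means an oracle for the whole space.

**Theorem 3.** *There are constants $A_0,\beta$ with the following property. For every graph energy and $0<\alpha\le\frac12$, an $A_0$-oracle can be constructed with probability at least $1-\alpha$. The construction and each call take $O(m\log^\beta(m/\alpha))$ operations.*

Sections 2–6 prove Theorem 3, and Section 7 deduces Theorem 1. We first show that a poor oracle can be improved.

**Lemma 4.** *Given an $A$-oracle for $Y$ with $A\ge2$, each of the following tasks takes $A^{O(1)}$ calls and $mA^{O(1)}$ further operations.*

*(a) Simulate a call of an $A_0$-oracle for $Y$, where $A_0$ depends only on $\sigma,q$.*

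*(b) Given $x_0$, find $x\in x_0+Y$ with $\|x\|\le\max\{\frac12\|x_0\|,\ C\operatorname{dist}(x_0,Y)\}$.*

*(c) Given $b$ and $B\ge\|b\|_Y$, find $b_1$ with $\|b_1\|_Y\le B/2$ and $\|b-b_1\|_*\le CB$.*

*Proof.* For almost all $|t|\le M$, admissibility gives $\phi''(t)\le(q-1)\phi'(M)M^{1-\sigma}|t|^{\sigma-2}$. Hence, on $[-M,M]$,
$$|\phi'(t)-\phi'(t')|\le C\phi'(M)(|t-t'|/M)^{\sigma-1}.$$
Apply this on each edge with $M=|\nabla_ex|+|\nabla_ey|$. For $0\le\eta\le1$ we obtain
$$\Theta(x+\eta y)\le\Theta(x)+\eta\langle\Theta'(x),y\rangle+C\eta^\sigma(\Theta(x)+\Theta(y)).\tag{3}$$

Suppose $\|x_0\|\le1$ and $\|b\|_Y\le1$, and fix a small constant $\tau>0$. On $x_0+Y$ consider $F(x)=\Theta(x)-\langle b,x-x_0\rangle$. By (1), on the sublevel set $\{F\le F(x_0)\}$ we have $\|x\|\le C$ and $|F|\le C$.

Start at $x_0$. At the current $x$, apply the oracle to $r=b-\Theta'(x)$ and call the answer $y$. Stop if $\langle r,y\rangle\le\tau/A$. Otherwise move to $x+\eta y$ with $\eta=c(\tau/A)^{1/(\sigma-1)}$. By (3), this lowers $F$ by at least $\eta\tau/(2A)$. So after $A^{O(1)}$ steps we stop with $\|x\|\le C$ and $\|b-\Theta'(x)\|_Y\le\tau$. By convexity,
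$$F(x)\le F(x')+\tau\|x-x'\|\qquad(x'\in x_0+Y).\tag{4}$$

(a) Suppose first that $\frac12\le\|b\|_Y\le1$, and take $x_0=0$. A small constant multiple $x'$ of a unit vector attaining $\|b\|_Y$ has $F(x')\le-c$. For small $\tau$, (4) gives $\langle b,x\rangle\ge c/2$, so $x/\|x\|$ is an answer of constant quality. In general, one call determines $\|b\|_Y$ within a factor $A$. Try the $O(\log A)$ relevant dyadic rescalings of $b$, with the above cap on the number of steps, and keep the best answer.

(b) Normalize $\|x_0\|=1$ and take $b=0$. If $\operatorname{dist}(x_0,Y)\le\tau$, then (4) gives $\Theta(x)\le C\tau\le2^{-q}$, so $\|x\|\le\frac12$. Otherwise $x_0$ itself is acceptable. Return whichever has the smaller norm.

(c) Run the procedure for $b/B$ with $x_0=0$, and put $b_1=b-B\Theta'(x)$. We have $\|\Theta'(x)\|_*\le C$ because $\langle\Theta'(x),y\rangle\le\Theta(x+y)$. ∎

## 3. Decomposing a network

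A *network* $G$ is a multigraph with lengths $\ell_e>0$ and capacities $u_e>0$. Put
$$[t]_r=(|t|-r)_+,\qquad\Phi_G(x)=\sum_eu_e[\nabla_ex]_{\ell_e}.$$
For $L\ge1$,
$$[s+t]_{r+r'}\le[s]_r+[t]_{r'},\qquad[Lt]_{Lr}=L[t]_r,\qquad L\Phi_G(x)\le\Phi_G(Lx).\tag{5}$$
For an edge set $F$, let $u(F)$ be its total capacity and $\deg_F(v)$ the total capacity of its edges at $v$. We omit $F$ when it consists of all edges.

A *flow* assigns weights $f_\gamma\ge0$ to simple paths $\gamma$, where one-vertex paths are allowed. Its value is $|f|=\sum f_\gamma$. It has *congestion at most $\kappa$* if the paths through each edge $e$ have total weight at most $\kappa u_e$. Let $\nabla_\gamma x$ be the difference of $x$ between the ends of $\gamma$. If such a flow uses only paths of length at most $r$, then (5) gives
$$\sum_\gamma f_\gamma[\nabla_\gamma x]_r\le\kappa\,\Phi_G(x).\tag{6}$$
An *$(s,t)$-flow* is one in which the paths starting at $v$ have weight at most the supply $s_v$, and those ending at $v$ have weight at most the sink capacity $t_v$.

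From now on $\Lambda\ge2$ is a parameter, eventually polylogarithmic. In Sections 3 and 4, $m$ bounds the numbers of vertices and edges. A network is *bounded* if $m$, the lengths, the capacities and their reciprocals are at most $2^{O(\Lambda)}$.

"With high probability" means with probability at least $1-2^{-C\Lambda}$, where $C$ can be any prescribed constant at the price of constant factors. Only $2^{O(\Lambda)}$ such events occur, so a union bound covers them all.

**Lemma 5.** *Let $s,t\ge0$, $\kappa\ge1$, $\delta>0$ and $N\in\mathbb N$ be given, and put $\hat\ell_e=\lceil\ell_e/\delta\rceil$. In $O(Nm\log(2m))$ operations one finds an $(s,t)$-flow $f$ of congestion at most $\kappa$, a vertex set $X$, and a random set of marked edges, such that:*

1. *The flow uses $O(m)$ paths, each with at most $N$ edges and length at most $N\delta$.*
2. *No path enters $X$. Every unmarked edge leaving $X$ carries flow $\kappa u_e$.*
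3. *All supply outside $X$ and all sink capacity inside $X$ are used.*
4. *Each edge is marked with probability at most $2\hat\ell_e/N$.*
5. *Every $(s,t)$-flow of congestion at most $\kappa$ that avoids the marked edges has value at most $|f|$.*

*Proof.* Replace each edge by two opposite arcs of capacity $\kappa u_e$ and cost $\hat\ell_e+\frac12$. Maintain an arc flow and integer labels $\pi$, both initially zero. The reduced cost of a residual arc $v\to w$ is its cost minus $\pi_v-\pi_w$, where cancelling flow has the opposite cost. Reduced costs lie in $\mathbb Z+\frac12$. Call a residual arc *active* if its reduced cost is $-\frac12$. We keep all reduced costs at least $-\frac12$ and the active graph acyclic.

Repeat the following $N$ times. Add a blocking flow in the active graph from the remaining supply to the remaining sink capacity. Then raise $\pi$ by one on the set $Z$ reachable from the remaining supply along active arcs.

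The blocking flow creates only arcs of reduced cost $\frac12$. Arcs leaving $Z$ were not active, and no arc entering $Z$ is active afterwards. So both invariants persist.

At the end, vertices with remaining supply have label $N$, and vertices with remaining sink capacity have label $0$. An arc $v\to w$ carrying flow has $\pi_v-\pi_w\ge\hat\ell_e$, so a path decomposition gives 1. An unsaturated arc has $\pi_v-\pi_w\le\hat\ell_e+1$.

Choose $j\in\{1,\dots,N\}$ uniformly, put $X=\{\pi\ge j\}$, and mark the edges whose arc out of $X$ is unsaturated. This gives 2–4.

By 2 and 3, $|f|$ equals the supply outside $X$, plus the sink capacity inside $X$, plus the flow across the cut. Any competing path starts outside $X$, ends in $X$, or crosses an unmarked cut edge. This gives 5. ∎

If $s$, $t$ and $\kappa u$ are integer multiples of a common number, then so is this flow.

The next lemma produces parts on which a Poincaré inequality holds, for a measure that includes the newly cut edges.

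**Lemma 6.** *There is $T=O(\Lambda^2)$ with the following property. Let $G$ be bounded, let $F$ be an edge set, and put $r=N\delta$. In $mN\Lambda^{O(1)}$ operations one finds a vertex partition $\mathcal P$, an edge set $F'$ and a set of marked edges, such that:*

1. *$u(F')\le u(F)/2$, and every edge between different parts is marked or lies in $F'$.*
2. *Each edge is marked with probability at most $2T\hat\ell_e/N$.*
3. *Let $\mu=\deg_F+\deg_{F'}$, and let $\bar x_U$ be the $\mu$-average of $x$ on $U$ (zero if $\mu(U)=0$). With high probability, for all $x$,*
$$\sum_{U\in\mathcal P}\sum_{v\in U}\mu_v[x_v-\bar x_U]_{2Tr}\le32T^2\Phi_G(x).$$

*Proof.* We need an elementary fact. Let $z$ be a random variable with finitely many values. After possibly replacing $z$ by $-z$, there is $\zeta\ge\mathbb Ez$ with
$$\Pr(z>\zeta)\le\tfrac12,\qquad\mathbb E(z-\zeta)_+^2\ge\tfrac17\operatorname{Var}z.\tag{7}$$
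To see this, assume $\mathbb Ez=0$ and that $z$ has a median $a\le0$. Put $I_1=\mathbb Ez_+^2$ and $I_2=\mathbb E(a-z)_+^2$. Then
$$|a|/2\le\mathbb Ez_-=\mathbb Ez_+\le\sqrt{I_1/2}.$$
Hence $\operatorname{Var}z\le I_1+2I_2+2a^2\le5I_1+2I_2$. So one of the pairs $(z,0)$ and $(-z,-a)$ satisfies (7).

**The algorithm.** Put $\kappa=2T$. We maintain a partition, a measure $\mu$, and for each $v$ with $\mu_v>0$ a probability vector $P_v$ on the vertices. Think of $P_v$ as a label carried by the mass at $v$. Initially there is one part, $\mu=\deg_F$, and $P_v$ is the unit vector at $v$.

In each of $T$ rounds, do the following in every part $U$ with $\mu(U)>0$.

- Draw a standard Gaussian vector $g$ and put $z_v=\pm\langle P_v,g\rangle$. Choose the sign and $\zeta$ by (7), applied to $\mu$ normalized on $U$.
- Order $U$ by $z$. Let $s$ be the top quarter of the mass and $t$ the bottom half, splitting the mass of a vertex if necessary. Apply Lemma 5 in $G[U]$.
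- For each path $\gamma$, with ends $a$ and $b$, give mass $f_\gamma$ at each end the new label $(P_a+P_b)/2$.
- Add the unmarked edges between $X$ and $U\setminus X$ to $F'$. If $\gamma$ crosses such an edge, create mass $f_\gamma/\kappa$ with label $(P_a+P_b)/2$ at each end of that edge.
- Average the labels at each vertex, and split $U$ into $X$ and $U\setminus X$.

The vectors $P_v$ are never stored. We compute $z$ by applying the previous averaging steps to $g$.

Claim 2 is immediate. An edge added to $F'$ carries flow $\kappa u_e$, so it creates exactly mass $u_e$ at each end. Thus $\mu=\deg_F+\deg_{F'}$ throughout. A path crosses the cut at most once, so a round creates mass at most $\mu(U)/(2\kappa)$ in $U$. The total mass therefore stays below $4u(F)$. Each round adds capacity at most $u(F)/\kappa$ to $F'$, which proves 1.

**The labels in a part become close.** Let $\bar P_U$ be the average label on $U$, and put
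$$\mathcal V_U=\sum_{v\in U}\mu_v|P_v-\bar P_U|^2,\qquad\Psi=\sum_U\mu(U)\mathcal V_U .$$
Consider one round in $U$. Let $s'$ be the unused supply, and put
$$D_1=\tfrac12\sum_\gamma f_\gamma|P_a-P_b|^2,\qquad D_2=\sum_vs'_v|P_v-\bar P_U|^2 .$$

Relabelling lowers the weighted sum of squared distances to $\bar P_U$ by $D_1$. The created mass adds at most $\mathcal V_U/\kappa$. The unused supply lies in $X$ and keeps its label, so $X$ accounts for at least $D_2$ of the resulting sum.

Also $t(X)\le|f|\le\mu(U)/4$, so $\mu(X)\le\frac34\mu(U)$. Averaging and recentring only decrease sums of squares. The two new parts therefore contribute at most
$$(1+\kappa^{-1})\,\mu(U)\big((1+\kappa^{-1})\mathcal V_U-D_1-D_2/4\big)\tag{8}$$
to $\Psi$.

The Gaussian quadratic form $\sum_{v\in U}\mu_v(z_v-\bar z_U)^2$ has mean $\mathcal V_U$ and second moment at most $3\mathcal V_U^2$. By the Paley–Zygmund inequality it is at least $\mathcal V_U/2$ with probability at least $1/12$. With probability at least $0.99$, we have $\langle w,g\rangle^2\le C\Lambda|w|^2$ for all vectors $w=P_a-P_b$ and $w=P_a-\bar P_U$.

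Recall that $\bar z_U\le\zeta$, and note that $z\le\zeta$ on the support of $t$. When both events occur,
$$C\Lambda(2D_1+D_2)\ge\sum_vs_v(z_v-\zeta)_+^2\ge\tfrac12\sum_{v\in U}\mu_v(z_v-\zeta)_+^2\ge\mathcal V_U/28 .$$
By (8), each round multiplies $\mathbb E\Psi$ by at most $(1+\kappa^{-1})^2(1-c/\Lambda)$.

For $T=C\Lambda^2$, Markov's inequality shows that finally $\Psi\le(\min_eu_e)^2/m$ with high probability. Every positive $\mu_v$ is at least $\min_eu_e$, and $\mu_v\mu_w|P_v-P_w|^2\le\Psi$ within a part. So $|P_v-P_w|_1\le1$. Equivalently,
$$\sum_j\min\{P_v(j),P_w(j)\}\ge\tfrac12\tag{9}$$
for any two vertices of positive mass in the same part.

**The Poincaré inequality.** Fix $x$. After round $i$, put
$$\psi_v=\sum_jP_v(j)[x_v-x_j]_{ir},\qquad\mathcal E_i=\sum_v\mu_v\psi_v .$$
Then $\mathcal E_0=0$. A round moves portions of the vectors $\mu_vP_v$ along paths. It also copies at most a $1/\kappa$ fraction of each and moves the copies along subpaths. The total mass moved along $\gamma$ or its subpaths is at most $2f_\gamma$. By (5) and (6),
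$$\mathcal E_{i+1}\le(1+\kappa^{-1})\mathcal E_i+2\kappa\Phi_G(x).$$
Hence $\mathcal E_T\le8T^2\Phi_G(x)$.

By (9), $[x_v-x_w]_{2Tr}\le2(\psi_v+\psi_w)$ within a part. Average over $w$ with Jensen's inequality, then sum over $v$ with weights $\mu_v$. The result is at most $4\mathcal E_T$, which proves 3. ∎

## 4. The trace theorem

Let $\Gamma$ be a set of vertices of $G$, called *terminals*. A network $H$ containing $\Gamma$ is an *$L$-model* of $(G,\Gamma)$ if the following hold.

- **(M1)** There is a linear map $R$ with $Rx=x$ on $\Gamma$ and $\Phi_H(Rx)\le\Phi_G(Lx)$ for all $x$.
- **(M2)** For every $y$ there is $x$ with $x=y$ on $\Gamma$ and $\Phi_G(x)\le\Phi_H(Ly)$.

A model of a model is a model, and the factors multiply. By (5), losses in lengths and in capacities can both be absorbed into $L$.

### 4.1 Compressing a bipartite network

**Lemma 7.** *Let $G$ be a bounded bipartite network with one side $\Gamma$ and all lengths equal to $h$. In $m\Lambda^{O(1)}$ operations one finds, with high probability, a $\Lambda^{O(1)}$-model with $O(\Lambda^2|\Gamma|)$ edges. Its edges have length $h$, and its total capacity is at most four times that of $G$.*

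*Proof.* We first describe a *star step* for any bounded network with all lengths $h$. Apply Lemma 6 with $F$ the set of all edges, $\delta=h$ and $N=8T$. In each part containing an edge, replace the internal edges by a star with a new centre. The star edge to $v$ has length $h$ and capacity equal to that of the internal edges at $v$. Repeat on the edges between parts.

The expected remaining capacity shrinks by a factor $3/4$ each time. So with high probability no edge remains after $O(\Lambda)$ repetitions. Every old vertex now has degree $O(\Lambda)$, and the total capacity has doubled. The result is a $\Lambda^{O(1)}$-model with all old vertices as terminals. Indeed, (M1) follows from Lemma 6 by giving each centre the value $\bar x_U$, and (M2) follows from (5).

Apply the star step to $G$. Each star contains a terminal, and the stars of one repetition are disjoint. So there are $O(\Lambda|\Gamma|)$ centres.

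Next contract each old nonterminal $v$ into the centre $c(v)$ joined to it by the edge of largest capacity. Property (M2) is trivial for a contraction. For (M1), restrict $x$ to the remaining vertices and use
$$u_{vc}[x_c-x_{c(v)}]_{2h}\le u_{vc}[x_c-x_v]_h+u_{vc(v)}[x_v-x_{c(v)}]_h ,$$
together with the degree bound at $v$.

Only $O(\Lambda|\Gamma|)$ vertices remain. A second star step finishes the proof. ∎

### 4.2 One length scale

**Lemma 8.** *Let $G$ be bounded, with capacities that are powers of two. Let $K\in\mathbb N$ and $h>0$ satisfy $K,h,1/h\le2^{O(\Lambda)}$. In $m(K\Lambda)^{O(1)}$ operations one finds, with high probability, a network $H_h$ containing $\Gamma$ with the following properties.*

*It has $O(\Lambda^2|\Gamma|)$ edges, all of length $h$, and total capacity at most $\Lambda^{O(1)}$ times that of $G$. It satisfies (M1) with $L=\Lambda^{O(1)}$. Moreover,*
$$\sum_\gamma f_\gamma[\nabla_\gamma y]_h\le\Phi_{H_h}(Ly)\tag{10}$$
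*for all $y$ and all flows in $G$ of congestion at most one whose paths join terminals, have at most $K$ edges, and have length at most $h$.*

*Proof.* Delete the edges longer than $h$. We describe one random *run*, and average many runs at the end. All calls of Lemmas 5 and 6 in a run use
$$\delta=h/K,\qquad N=16IK,\qquad r=N\delta=16Ih .$$
Here $I=O(\Lambda^4)$ bounds the number of calls of Lemma 5 that involve any given edge, as the construction will show. Note that $r/h$ does not depend on $K$.

**Step 1: a separator.** Let $S$ be a vertex set with $|S|\ge2$. We partition it into *children* of size at most $|S|/2$. We also find an edge set $F_S$ of $G[S]$ containing every unmarked edge between different children, and a linear functional $\xi_S=\xi_S(x)$. With $\mu_S=\deg_{F_S}$ they will satisfy
$$\sum_v\mu_S(v)[x_v-\xi_S]_{3Tr}\le65T^2\Phi_{G[S]}(x).\tag{11}$$

Maintain a partition $\mathcal Q$ of $S$ into sets of size at most $|S|/2$, and a set $F$ containing all unmarked edges between its parts. Start with singletons and all edges of $G[S]$. Apply Lemma 6 to $G[S]$ and $F$. If every part of $\mathcal P$ has size at most $|S|/2$, replace $(\mathcal Q,F)$ by $(\mathcal P,F')$ and repeat.

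The capacity of $F$ halves each time, and $F=\emptyset$ gives $\mathcal P=\{S\}$. So after $O(\Lambda)$ repetitions some part $U$ has size greater than $|S|/2$.

Take as children the nonempty sets among $S\setminus U$ and $Q\cap U$ for $Q\in\mathcal Q$. Let $F_S$ consist of the edges of $F\cup F'$ with an end in $U$, and put $\xi_S=\bar x_U$. Lemma 6 controls one end of each edge of $F_S$. The other end is controlled through the edge itself, by (5) and $\ell_e\le r$. This proves (11).

Applying this recursively gives a tree of sets of depth $D=O(\Lambda)$, whose leaves are singletons. For a leaf $S=\{v\}$, put $\mu_S(v)=\deg(v)$ and $\xi_S=x_v$. Then (11) holds for leaves too.

**Step 2: the network of one run.** For each $S$ in the tree, apply Lemma 5 in $G[S]$ with $\kappa=1$ in the following ways.

- Use supply $\deg$ on $\Gamma\cap S$ and sink capacity $\mu_S$. Let $\nu_S$ be the supply used and $|\nu_S|$ its total.
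- For each strict ancestor $S'$, use supply $\mu_S$ and sink capacity $\mu_{S'}|_S$. Let $c_{SS'}$ be the minimum of the flow value and $|\nu_S|$.

An edge takes part in $O(D(\Lambda T+D))=O(\Lambda^4)$ calls, as claimed.

The network $H$ has the terminals and one centre for each nonleaf set. We identify a terminal leaf with its terminal. Join the centre $S'$ to each $v\in\Gamma\cap S'$ by an edge of length $h$ and capacity
$$\nu_{S'}(v)+\sum_{S\subsetneq S'}c_{SS'}\frac{\nu_S(v)}{|\nu_S|}.\tag{12}$$
Omit terms with $|\nu_S|=0$, edges of zero capacity, and isolated centres. The capacity (12) is at most $(D+1)\deg(v)$. By the integrality remark after Lemma 5, its nonzero values are at least $2^{-O(\Lambda)}$. So $H$ is bounded.

**Step 3: the upper bound.** Let $Rx$ take the value $\xi_S$ at the centre $S$. For $S\subseteq S'$, put
$$\mathcal E(S,S')=\sum_{v\in S}\mu_{S'}(v)[x_v-\xi_{S'}]_{3Tr}.$$
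Applying (5) and (6) to the flows of Step 2 gives
$$\sum_v\nu_S(v)[x_v-\xi_S]_{4Tr}\le\Phi_{G[S]}(x)+\mathcal E(S,S),$$
$$c_{SS'}[\xi_S-\xi_{S'}]_{7Tr}\le\Phi_{G[S]}(x)+\mathcal E(S,S)+\mathcal E(S,S').$$
For the term indexed by $S$ in (12), compare $x_v$ with $\xi_{S'}$ through $\xi_S$, and use $c_{SS'}\le|\nu_S|$. Sets of equal depth are disjoint. Summing with (11) therefore gives
$$\sum_{e\in H}u_e[\nabla_eRx]_{11Tr}\le CD^2T^2\Phi_G(x).$$
By (5), this is (M1) with $L=\Lambda^{O(1)}$.

**Step 4: the lower bound for unmarked paths.** Let $f$ be a flow as in the statement, without one-vertex paths. Take a path with no marked edge. Follow it from its start, recording the smallest tree set that contains the portion traversed so far. This gives a chain
$$S_0\subsetneq S_1\subsetneq\dots\subsetneq S_j,\qquad j\le D,$$
where $S_0$ is the starting leaf. The edge at which the record changes to $S_i$ joins different children of $S_i$. It therefore belongs to $F_{S_i}$.

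Consider all such paths whose chain contains a given step $S\to S'$. Take the portion of each during which the record equals $S$. These portions lie in $G[S]$ and form a $(\mu_S,\mu_{S'}|_S)$-flow of congestion at most one. Indeed, each is followed by an edge of $F_{S'}$. Each is preceded by an edge of $F_S$, unless $S$ is a leaf, in which case the supply bound is the degree.

Likewise, their initial segments, stopped at the edge where the record becomes $S$, are feasible for the problem defining $\nu_S$. (For a leaf, take the one-vertex segments.) By property 5 of Lemma 5, the total weight of these paths is at most $c_{SS'}$.

For every $y$ on $H$,
$$c_{SS'}[y_S-y_{S'}]_{2h}\le\sum_vc_{SS'}\frac{\nu_S(v)}{|\nu_S|}\big([y_v-y_S]_h+[y_v-y_{S'}]_h\big).$$
By (12), the sum over all pairs $S\subsetneq S'$ is at most $D\Phi_H(y)$.

The same argument applies to the reversed paths. The two chains of a path end at the same set, namely the smallest one containing the whole path. Hence
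$$\sum_{\gamma\text{ unmarked}}f_\gamma[\nabla_\gamma y]_{4Dh}\le2D\,\Phi_H(y).\tag{13}$$

**Step 5: averaging.** One run marks $e$ with probability at most $2I\hat\ell_e/N=\hat\ell_e/(8K)$. Make $M=\lceil CK\Lambda\rceil$ independent runs. By Chernoff's bound, with high probability every edge is marked in at most $M\hat\ell_e/(4K)$ of them.

A path with at most $K$ edges and length at most $h$ has $\sum_{e\in\gamma}\hat\ell_e\le2K$. So *every* such path is unmarked in at least half of the runs.

Glue the $M$ networks along $\Gamma$ and divide their capacities by $M$. Property (M1) persists. Averaging (13) and using (5) gives (10) with $L=4D$. Finally, apply Lemma 7. Inequality (10) passes to the compressed network by (M2), because its left side depends only on $y|_\Gamma$. ∎

### 4.3 All paths and all scales

Fix an integer $2\le k\le2^\Lambda$. Call a component of a subgraph *large* if it has at least $k$ edges, and *small* otherwise.

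In each large component, take a closed walk that traverses every edge once in each direction, and select every $k$-th vertex on it. We call the selected vertices the *net* of the subgraph. It has at most $3m/k$ elements.

From either end of any edge in a large component, we can follow the closed walk along that edge to the next selected position. This *escape walk* has at most $k$ edges. All escape walks of the subgraph together use any given edge at most $2k$ times.

Let $G_{\ell,u}$ be the subgraph of edges with length at most $\ell$ and capacity at least $u$. If $G$ is bounded and its lengths and capacities are powers of two, there are $O(\Lambda^2)$ relevant pairs $(\ell,u)$.

**Theorem 9 (trace theorem).** *Let $G$ be connected and bounded, with lengths and capacities that are powers of two. Let $\Gamma\ne\emptyset$ contain the net of every $G_{\ell,u}$. In $m(k\Lambda)^{O(1)}$ operations one finds, with high probability, a connected $\Lambda^{O(1)}$-model $H$ with $O(\Lambda^3|\Gamma|)$ edges.*

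*The lengths of $H$ lie in $[\min\ell_e,\ 2m\max\ell_e]$. Its total capacity is at most $\Lambda^{O(1)}$ times that of $G$.*

*Proof.* Put $M=\lceil Ck\Lambda^2\rceil$ and $K=(M+3)k$. Let $H$ be the union, glued along $\Gamma$, of the networks $H_h$ of Lemma 8 for all powers of two $h$ in the stated range. Property (M1) and the size bounds follow by summation.

To prove (M2), write
$$u_e[\nabla_ex]_{\ell_e}=\max_{|g_e|\le u_e}\big(g_e\nabla_ex-\ell_e|g_e|\big).$$
Linear programming duality and path decomposition give a flow $f$ between terminals, of congestion at most one, with
$$\min_{x=y\text{ on }\Gamma}\Phi_G(x)=\sum_\gamma f_\gamma\big(|\nabla_\gamma y|-\ell(\gamma)\big).\tag{14}$$

Its paths may have many edges, so we make them visit terminals more often. Cut each path into blocks of $k$ consecutive edges and a remainder. Consider a block with largest length $\ell$ and smallest capacity $u$. It lies in a large component of $G_{\ell,u}$. Its *detour* starts at an edge of the block with capacity $u$, follows the escape walk in $G_{\ell,u}$ to a terminal, and returns.

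Insert the detour in every $M$-th block, and average over the $M$ possible offsets. A detour has at most $2k$ times the length of its block. So the total weighted length at most doubles.

For a fixed pair $(\ell,u)$, the flow entering any one escape walk is at most $u/M$. The additional load on an edge $e$ of $G_{\ell,u}$ is thus at most $4ku/M\le4ku_e/M$. Summing over the pairs shows that the congestion is at most two.

Now cut the walks at terminals and erase loops. We obtain a flow $f'$ of congestion at most two, on paths between terminals with at most $K$ edges. The quantity (14) is at most
$$\sum_\gamma f'_\gamma\big(|\nabla_\gamma y|-\ell(\gamma)/2\big).$$
If $h/2<\ell(\gamma)\le h$, the bracket is at most $\frac14[\nabla_\gamma(4y)]_h$. Applying (10) to $f'/2$ at each scale bounds the sum by $\Phi_H(4Ly)$. This proves (M2).

Finally, discard the components of $H$ without terminals. If two components remained, a large multiple of the indicator of one would contradict (M2), since $G$ is connected. ∎

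## 5. Functions that vanish on the terminals

Let $\Theta$ be a graph energy with $m$ edges and $1/W\le a_e\le W$. Assume $m,W,k\le2^\Lambda$.

A *level* is a power of two $\lambda$ with $1/(2m)<\lambda\le1$. Let $\ell_{e,\lambda}$ be the least power of two with $\phi_e(\ell_{e,\lambda})\ge\lambda$. Then
$$\lambda\le\phi_e(\ell_{e,\lambda})\le2^q\lambda,\qquad\lambda a_e\le\ell_{e,\lambda}\le2a_e.\tag{15}$$

Define a bounded network $G$ with one copy of each edge $e$ for each level. The copy has length $\ell_{e,\lambda}$ and capacity $\lambda/\ell_{e,\lambda}$. For a power of two $\ell$, let $G^{\lambda,\ell}$ be the spanning subgraph formed by the level-$\lambda$ copies of length at most $\ell$.

Let $\Gamma$ consist of the ground $o$, all vertices incident to more than $k$ original edges, and the nets of all the subgraphs $G_{\ell,u}$ and $G^{\lambda,\ell}$. Then
$$|\Gamma\setminus\{o\}|=O(m\Lambda^3/k).\tag{16}$$
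Put $Y=\{x:x=0\text{ on }\Gamma\}$.

**Lemma 10.** *There is a $(k\Lambda)^{O(1)}$-oracle for $Y$ that uses $m\Lambda^{O(1)}$ operations.*

*Proof.* Let $\ell$ range over the powers of two from the smallest to the largest length in $G$. A *cell of type $(\lambda,\ell)$* is a component of $G^{\lambda,\ell/2}$ that misses $\Gamma$. A cell is small, so it has at most $k$ vertices and at most $k^2$ incident original edges. Every edge leaving it has $\ell_{e,\lambda}\ge\ell$.

A *test vector* is a sum $\ell\sum\pm\mathbf 1_S$ over at most $1/\lambda$ cells $S$ of one type $(\lambda,\ell)$. By (15), its energy, and hence its norm, is $O(k^2)$.

Given $b$, sort the cells of each type by $|\langle b,\mathbf 1_S\rangle|$. This finds the test vector whose pairing with $b$ is largest. Call that pairing $B$, and return the vector, normalized. It suffices to show that
$$\langle b,x\rangle\le Ck^3\Lambda^3B\qquad\text{whenever }x\in Y,\ \Theta(x)\le1 .$$

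**Truncation.** Fix a level $\lambda$. Call an edge *bad* if $|\nabla_ex|>\ell_{e,\lambda}$. There are fewer than $1/\lambda$ bad edges.

For each vertex in a large component of $G^{\lambda,\ell}$, fix one escape walk. Let $Z_\lambda$ be the set of nonterminals $v$ such that, for some $\ell$, one of the following holds:

- the component of $v$ in $G^{\lambda,\ell}$ is small and contains a bad edge;
- that component is large and the escape walk of $v$ contains a bad edge.

Then $|Z_\lambda|=O(k\Lambda/\lambda)$ and $Z_1=\emptyset$.

Identify all terminals to one point. Let $\rho_\lambda(v,w)$ be the minimum, over paths from $v$ to $w$, of the largest $\ell_{e,\lambda}$ on the path. This is a metric on the quotient.

Outside $Z_\lambda$, the function $x$ is $2k$-Lipschitz for $\rho_\lambda$. Indeed, let $v,w\notin Z_\lambda$ and $\rho_\lambda(v,w)=\ell>0$. If the component of one of them in $G^{\lambda,\ell}$ misses $\Gamma$, then it is small, contains both, and has no bad edge. Otherwise each is joined to $\Gamma$ in $G^{\lambda,\ell}$ by at most $k$ edges that are not bad, so $|x_v|,|x_w|\le k\ell$.

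Let $x^\lambda$ be a $2k$-Lipschitz extension of $x$ from the complement of $Z_\lambda$. Below the lowest level put $x^\lambda=0$. Then
$$x=\sum_\lambda y^\lambda,\qquad y^\lambda=x^\lambda-x^{\lambda/2}\in Y .$$
Since $\rho_{\lambda/2}\le\rho_\lambda$, the function $y^\lambda$ is $4k$-Lipschitz for $\rho_\lambda$. Its support has size $O(k\Lambda/\lambda)$. At the lowest level this holds because there are at most $m+1$ vertices.

**Expansion.** Let $y=y^\lambda$. Define $\pi_\ell y$ on each component of $G^{\lambda,\ell}$ as zero if the component meets $\Gamma$, and otherwise as the value of $y$ at a fixed vertex of the component. Telescoping gives
$$y=\sum_\ell(\pi_{\ell/2}y-\pi_\ell y).$$
Each summand is a combination of indicators of cells of type $(\lambda,\ell)$. Its coefficients have modulus at most $4k\ell$, and at most $2k|\operatorname{supp}y|=O(k^2\Lambda/\lambda)$ of them are nonzero.

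Splitting these cells into groups of size $1/\lambda$ bounds the pairing of the summand with $b$ by $Ck^3\Lambda B$. There are $O(\Lambda^2)$ types, which completes the proof. ∎

## 6. Proof of Theorem 3

### 6.1 The two-level step

**Lemma 11.** *In the setting of Section 5, one can construct with high probability, in $m(k\Lambda)^{O(1)}$ operations, a graph energy $\Theta^c$ with these properties:*

1. *It has at most $m\Lambda^{O(1)}/k$ edges.*
2. *Its numbers $a_e$ and $1/a_e$ are at most $W(m\Lambda)^{O(1)}$.*
3. *A call of an $A_0$-oracle for $\Theta$ reduces to $\Lambda^{O(1)}$ calls of an $A_0$-oracle for $\Theta^c$ and $m(k\Lambda)^{O(1)}$ further operations.*

*Proof.* If $\Gamma=\{o\}$, then $Y$ is the whole space. Lemmas 10 and 4(a) suffice, and we take $\Theta^c$ empty. Otherwise, let $H$ be the $L$-model of $(G,\Gamma)$ given by Theorem 9.

**The coarse energy.** Let $\theta$ be the admissible function with $\theta'(t)=\min\{t^{\sigma-1},t^{q-1}\}$ for $t>0$. It satisfies
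$$[t]_1\le\theta(t)\le\min\{|t|^\sigma,|t|^q\}.$$
Define
$$\Theta^c(y)=\sum_{e\in H}(u_e\ell_e+\eta)\,\theta(\nabla_ey/\ell_e),\qquad\eta=\frac1{|E(H)|(2m)^q},$$
and write $\|\cdot\|_c$ for its norm.

Claim 1 follows from (16). Since $\min\{1,s\}\le\theta^{-1}(s)\le1+s$, each coarse edge satisfies
$$\tfrac12\min\{\ell_e,1/u_e\}\le a_e\le\ell_e(1+1/\eta).$$
Claim 2 now follows from (15) and the bounds in Theorem 9.

**Restriction is bounded.** For any network, define
$$\widehat\Phi(x)=\sum_eu_e\ell_e\,\theta(\nabla_ex/\ell_e)=\int_0^\infty\Phi(x/s)\,s\,\theta''(s)\,ds .$$
Let $\|x\|\le1$. By (1) and (15), $\lambda\theta(t/\ell_{e,\lambda})\le\phi_e(t)$. Since $R$ is linear, integrating (M1) gives
$$\widehat\Phi_H(Rx/L)\le\widehat\Phi_G(x)=O(\Lambda).$$
Also $\Phi_G(x/(2m))=0$ by (2) and (15). So (M1) gives $|\nabla_eRx|\le2mL\ell_e$ on every edge of $H$. The terms with $\eta$ therefore contribute at most one to $\Theta^c(Rx/L)$. We conclude that
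$$\|Rx\|_c\le C\Lambda L\|x\|.\tag{17}$$

**Extension is bounded.** We first show that $\Phi_G(x)\le1$ implies $\Theta(x)\le C$. Fix $e$ and put $t=|\nabla_ex|$. The level-one copy gives $t\le2\ell_{e,1}$.

If $t\le2\ell_{e,\lambda}$ at every level, then $\phi_e(t)\le C/m$. Otherwise take the largest $\lambda$ with $t>2\ell_{e,\lambda}$. Then $t\le2\ell_{e,2\lambda}$, so $\phi_e(t)\le C\lambda$, while the level-$\lambda$ copy contributes at least $\lambda$ to $\Phi_G(x)$. Summing over $e$ proves the implication.

Since $\Phi_H\le\Theta^c$, property (M2) now gives
$$\min\{\|x\|:x=y\text{ on }\Gamma\}\le CL\|y\|_c.\tag{18}$$

**The oracle.** By (2), the operators that set a vector to zero on $\Gamma$, or off $\Gamma$, have norm $2^{O(\Lambda)}$. Given $b$, proceed as follows, using the oracle of Lemma 10 inside Lemma 4.

First, use Lemma 4(a) to find $x_1\in Y$ with $\|x_1\|\le1$ and
$$B:=A_0\langle b,x_1\rangle\ge\|b\|_Y .$$

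Second, apply Lemma 4(c) $O(\Lambda)$ times, and then delete the entries outside $\Gamma$. The successive changes form a geometric series, and the deleted part has dual norm at most $B$. We obtain $b'$, supported on $\Gamma$, with $\|b-b'\|_*\le CB$.

Third, call the coarse oracle on $b'$. By (17), it returns $y$ with $\|y\|_c\le1$ and
$$\langle b',y\rangle\ge\|b'\|_*/(C\Lambda L).$$

Fourth, extend $y|_\Gamma$ by zero and apply Lemma 4(b) $O(\Lambda)$ times. By (18), the result has norm at most $CL$. Dividing by $CL$ gives $x_2$ with $\|x_2\|\le1$ and
$$\langle b,x_2\rangle\ge\frac{\|b\|_*}{C\Lambda L^2}-CB .$$

The better of $x_1$ and $x_2$ is therefore the answer of a $\Lambda^{O(1)}$-oracle for $\Theta$. It costs one coarse call and $m(k\Lambda)^{O(1)}$ further operations. Its quality does not depend on $k$. Applying Lemma 4(a) to this oracle proves claim 3. ∎

### 6.2 The recursion

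Assume first that $W\le(2m)^{O(1)}$. Let $\Lambda^{c_1}$ bound the number of coarse calls in Lemma 11, and let $m\Lambda^{c_2}/k$ bound the coarse size. Set
$$\Lambda=C_0\log^2(m/\alpha),\qquad k=\lceil2\Lambda^{c_1+c_2}\rceil .$$

Apply Lemma 11 repeatedly, with these fixed parameters, until the energy is empty. There are $O(\log(2m))$ levels. Over all of them, $\log W$ grows by $O(\log(2m)\log(m\Lambda))$. So for large $C_0$, the conditions $m,W,k\le2^\Lambda$ hold throughout. The total failure probability is at most $\alpha$.

At depth $j$ there are at most $m(2\Lambda^{c_1})^{-j}$ edges. One top-level call causes at most $\Lambda^{c_1j}$ calls at that depth. The cost of a call is therefore at most
$$\sum_j2^{-j}\,m(k\Lambda)^{O(1)}=m\Lambda^{O(1)}.$$
The construction has the same bound.

### 6.3 Removing the range assumption

Put $\rho=8m^3$. Say that $e$ has *class* $j$ if $\rho^j\le a_e<\rho^{j+1}$. For each class $j$ that occurs, a *$j$-block* is a component of the spanning subgraph formed by the edges of class less than $j$. A $j$-block is *active* if it meets an edge of class $j$ or $j+1$.

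Define a graph energy $\Theta^\#$ as follows.

- Its vertices are a ground vertex and the pairs $(j,S)$, where $S$ is an active $j$-block. Pairs with $o\in S$ are identified with the ground.
- For each $j$, copy every edge of class $j$ or $j+1$ between the corresponding $j$-blocks, with the function $\phi_e(\rho^jt)$.
- Join each pair to the ground by an edge with the function $(t/(2m^2\rho))^2$.

There are at most $4m$ pairs and $6m$ edges, and all numbers $a_e$ of $\Theta^\#$ lie in $[1,\rho^2]$. So Section 6.2 applies to $\Theta^\#$. Put
$$Py=\sum_{(j,S)}\rho^jy_{j,S}\mathbf 1_S .$$
The blocks form a tree under inclusion. After sorting the edges, $P$ and $P^{\mathsf T}$ can be applied by passes through this tree.

Suppose $\|y\|_\#\le1$. Then $|y|\le2m^2\rho$. Consider $\nabla_ePy$ for an edge of class $i$. Terms with $j>i$ vanish. Terms with $j=i$ and $j=i-1$ are accounted for in $\Theta^\#(y)$. The remaining terms sum to at most $8m^2\rho^{i-1}\le a_e/m$. By convexity, $\|Py\|\le3$.

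Conversely, suppose $\|x\|\le1$. Let $I_e$ be the interval between the values of $x$ at the ends of $e$. Let $U_j$ be the set of points that lie in some $I_e$ of class $j$ and in none of lower class. Put
$$x^j_v=\int_0^{x_v}\mathbf 1_{U_j}(t)\,dt .$$
By connectedness, $x=\sum_jx^j$. Each $x^j$ is constant on $j$-blocks and satisfies
$$|x^j|\le m\rho^{j+1},\qquad|\nabla_ex^j|\le|\nabla_ex|.$$

Define $y_{j,S}=\rho^{-j}x^j|_S$ on the active blocks. Then $\Theta^\#(y)\le3$. The difference $x-Py$ consists of the contributions of inactive blocks. On an edge of class $i$, only those with $j\le i-2$ contribute, and their sum is at most $4m\rho^{i-1}$. By (2), $\|x-Py\|\le\frac12$.

It follows that the dual $\#$-norm of $P^{\mathsf T}b$ is at least $\|b\|_*/6$. To answer a query $b$, call the oracle for $\Theta^\#$ on $P^{\mathsf T}b$ and return $Py/3$. This loses only a constant factor, which Lemma 4(a) removes. Theorem 3 is proved. ∎

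## 7. Proofs of Theorem 1 and Corollary 2

Take $\sigma=\min\{p,2\}$ and $q=\max\{p,2\}$. The shifted functions of [1], defined by
$$\varphi_a(0)=0,\qquad\varphi_a'(t)=\max\{a,|t|\}^{p-2}t\qquad(a\ge0),$$
are admissible. For $\mathsf A(P)=|P|^{p-2}P$, it is proved in [1, Appendix B] that
$$(\mathsf A(P+Q)-\mathsf A(P))\cdot Q\simeq\varphi_{|P|}(|Q|),\qquad|\mathsf A(P+Q)-\mathsf A(P)|\simeq\varphi'_{|P|}(|Q|),\tag{19}$$
with constants depending only on $p$.

*Proof of Theorem 1.* Integrating (19) along a segment gives
$$J(x+y)-J(x)-\langle J'(x),y\rangle\simeq\Theta_x(y),\tag{20}$$
where $\Theta_x$ is the following graph energy with $O(m)$ edges.

In case (G), the edge functions are $\omega_e\varphi_{|\nabla_ex|}$.

In case (FE), take one vertex for each interior node and each component, and identify all boundary nodes with the ground. For each element $\tau$, each edge of $\tau$ and each component, add a graph edge with the function
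$$t\mapsto\omega_\tau|\tau|\,\varphi_{|\nabla x|_\tau}(t/h_\tau),\qquad h_\tau=\operatorname{diam}\tau .$$
Shape regularity makes $h_\tau|\nabla y|_\tau$ comparable to the largest nodal difference of $y$ on $\tau$. Together with (1), this gives (20).

Let $x^*$ minimize $J$, and suppose we know $\Delta\ge J(x)-J(x^*)$. We show that $O(1)$ applications of Theorem 3 reduce the error to $\Delta/2$.

Use the energy $\Theta=\Theta_x/\Delta$ and put $b=-J'(x)$. If the error exceeds $\Delta/2$, then (20) with $y=x^*-x$ gives
$$\langle b,y\rangle\ge\Delta/2+c\Delta\,\Theta(y)\ge c'\Delta\|y\|.$$
So the oracle returns $z$ with $\Theta(z)\le1$ and $\langle b,z\rangle\ge c''\Delta$. By (20) and (1), for $0<\eta\le1$,
$$J(x+\eta z)\le J(x)-c''\eta\Delta+C\eta^\sigma\Delta .$$
For a small fixed $\eta$, this lowers $J$ by a fixed fraction of $\Delta$. We accept a step only if it lowers $J$. After $O(1)$ steps the error is at most $\Delta/2$, and we replace $\Delta$ by $\Delta/2$.

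At the starting point $x=0$, the energy $\Theta_0$ is $p$-homogeneous, so $\Theta_0(y)=\|y\|^p$. By (20),
$$J(0)-J(x^*)\simeq\|f\|_*^{p/(p-1)} .$$
One oracle call therefore gives an initial $\Delta$ within a constant factor of the initial error.

In total we apply Theorem 3 $O(\log(1/\varepsilon))=O(m)$ times. Taking $\alpha=cm^{-11}$ completes the proof. ∎

*Proof of Corollary 2.* Let $p$ be conjugate to $p'$. Write the weighted norm as
$$|g|_\omega=\Big(\sum_e\omega_e^{1-p'}|g_e|^{p'}\Big)^{1/p'},$$
and let $f$ be the demand. With $x^*$ the minimizer in (G), the optimal flow is $g_e^*=\omega_e\mathsf A(\nabla_ex^*)$. By scaling, assume $|g^*|_\omega=1$, so that $\sum\omega_e|\nabla_ex^*|^p=1$.

Compute $x$ with relative energy accuracy $\varepsilon_1$, and put $g_e=\omega_e\mathsf A(\nabla_ex)$. Let $t_e=|\nabla_e(x-x^*)|$ and $M_e=\max\{t_e,|\nabla_ex^*|\}$. By (20), $\sum\omega_eM_e^{p-2}t_e^2\le C\varepsilon_1$, and hence $\sum\omega_eM_e^p\le C$. By (19) and the Cauchy–Schwarz inequality,
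$$|g-g^*|_\omega^{p'}\le C\sum_e\omega_eM_e^{p-1}t_e\le C\varepsilon_1^{1/2}.$$

Route the unmet demand on a spanning tree of maximum weight $\omega$. This correction equals the result of rerouting each $g_e^*-g_e$ along its tree path. That path has at most $m$ edges, each of weight at least $\omega_e$. So the correction has norm at most $m^2|g-g^*|_\omega$.

It suffices to take $\varepsilon_1=c(\varepsilon/m^2)^{2p'}$. Then $\log(1/\varepsilon_1)=O(\log(m/\varepsilon))=O(m)$, so the proof of Theorem 1 applies. ∎
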